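\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[OT2,OT1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assu}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\ord}{\mathrm{ord}}

\begin{document}
\title[Gross--Kohnen--Zagier in arbitrary rank]{A Gross--Kohnen--Zagier theorem in arbitrary rank and the anticyclotomic Mazur--Tate conjecture}
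\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G40; Secondary 11G05, 11R23, 11F33, 11F37}
\keywords{Mazur--Tate conjectures, Heegner points, derived heights, level raising, modular forms of half-integral weight}

\begin{abstract}
Let $E/\Q$ be an elliptic curve of any rank. Under standard assumptions on $p$, we determine the minimal order of vanishing of its theta elements over the non-anomalous ring class $p$-extensions of an imaginary quadratic field $K$. When $L(E^K,1)\neq0$, the leading terms define an element $\eta_K$ of the determinant of the $p$-adic Selmer group of $E/\Q$. We prove that $\eta_K$ varies with $K$ exactly as a square root of the algebraic part of $L(E^K,1)$. For semistable curves of odd conductor and root number $+1$, and for $K$ in Kohnen's classes, we also determine the signs: the $\eta_K$ are proportional to the Fourier coefficients of a modular form of weight $3/2$.
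\end{abstract}
\maketitle

\section{Introduction}
\subsection{Overview}
The anticyclotomic analogues of the conjectures of Mazur and Tate \cite{MT87} were formulated by Darmon \cite{Dar92} and Bertolini--Darmon \cite{BD96}. They concern theta elements built from special points attached to an imaginary quadratic field $K$, and they predict an order of vanishing and a leading term. Kim \cite{Kim} proves the accompanying ``weak main conjecture'' for a class of cyclic ring class extensions.

A main conjecture is a statement about ideals. At best it determines a leading term up to a $p$-adic unit, and there is a new unknown unit for every $K$. The main goal of this article is to find out how these units depend on $K$.

In rank zero and one the answer is classical. Gross periods \cite{Gro87} and Heegner points \cite{GKZ87} for varying $K$ are the coefficients of a modular form of weight $3/2$. In rank at least two the periods vanish and the points are torsion, so these theorems say nothing. We show that the same law governs the \emph{leading terms} of theta elements in every rank (Theorem \ref{thm:III}). The result is an identity of $p$-adic numbers, with no unit depending on $K$.

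Such an identity has content only if the leading terms are non-zero. Over the anticyclotomic $\Z_p$-extension this is a conjecture of Mazur and Bertolini--Darmon on the non-degeneracy of derived heights (see \cite{AC21}). We prove the corresponding non-vanishing for suitable tame extensions (Theorem \ref{thm:I}), which is enough for our purpose.

\subsection{Setting the stage}
\subsubsection{Modular setup}
Let $E/\Q$ be an elliptic curve of conductor $N$ with newform $f=\sum a_nq^n$, and let $p\geq5$ be a prime not dividing $N$. Let $K$ be an imaginary quadratic field of discriminant $-D_K$ prime to $Np$. We write $\chi_K$ for its quadratic character and $E^K$ for the twist of $E$. Write $N=N^+N^-$, where the primes of $N^+$ split in $K$ and those of $N^-$ are inert. We assume that $N^-$ is square-free. A square-free integer is called \textbf{definite} if it has an odd number of prime factors and \textbf{indefinite} otherwise. Both cases are allowed for $N^-$.

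For a number field $F$, put
$$\mathcal{X}(F)=\Sel_{p^\infty}(E/F)^\vee,\qquad S(F)=\varprojlim_n\Sel_{p^n}(E/F).$$
Fix a complex conjugation $\tau$. Let $r^\pm$ be the ranks of the $\tau$-eigenspaces $S^\pm$ of $S=S(K)$, and let $r=r^++r^-$. If $\Sha(E/K)[p^\infty]$ is finite, then $r^+$ and $r^-$ are the ranks of $E(\Q)$ and $E^K(\Q)$. Let $\mathfrak{s}_K$ be the order of $\mathcal{X}(K)_{\mathrm{tors}}$, that is, of $\Sha(E/K)[p^\infty]$ modulo its divisible part. Put
$$\rho=\begin{cases}\max(r^+,r^-)&\text{if $N^-$ is definite,}\\ \max(r^+,r^-)-1&\text{if $N^-$ is indefinite.}\end{cases}$$
We will see that $r$ is even in the first case and odd in the second.

\subsubsection{Anticyclotomic setup}
\begin{defn}[Non-anomalous extensions]
A \textbf{non-anomalous extension} is a finite $p$-extension $L/K$, contained in a ring class field of conductor prime to $N$, such that $p\nmid\#E(k_v)$ for every prime $v$ of $K$ ramified in $L$. Here $k_v$ is the residue field.
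\end{defn}
The group $G=\Gal(L/K)$ need not be cyclic, and the ramification may be tame or wild. Let $I$ be the augmentation ideal of $\Z_p[G]$, and let $x\mapsto x^*$ be the involution inverting $G$. The theta element, recalled in \S\ref{subsec:theta}, is
$$\theta_L\in A_L\otimes\Z_p[G],$$
where $A_L=\Z_p$ in the definite case and $A_L=S(L)$ in the indefinite case. Congruences modulo $I^k$ are understood modulo $A_L\otimes I^k$.

\subsection{Running hypotheses}
The following conditions are in force throughout.
\begin{assu}\label{assu}\hfill
\begin{enumerate}
\item[(H1)] The representation $G_\Q\to\mathrm{Aut}(E[p])$ is surjective.
\item[(H2)] $E[p]$ is ramified at every prime $q\,\|\,N$. Moreover, $N$ is square-free or $N^->1$.
\item[(H3)] $a_p\not\equiv0,\pm1\pmod p$.
\end{enumerate}
\end{assu}
For a semistable curve they hold for a set of primes $p$ of density one.

\subsection{Main theorems and arithmetic consequences}
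\begin{thm}[Main theorem I: the exact order of vanishing]\label{thm:I}\hfill
\begin{enumerate}
\item For every non-anomalous $L$, we have $\theta_L\equiv0\pmod{I^\rho}$.
\item If $p^e\nmid\rho!\sqrt{\mathfrak{s}_K}$, then $\theta_L\not\equiv0\pmod{I^{\rho+1}}$ for infinitely many cyclic non-anomalous $L$ of degree $p^e$.
\end{enumerate}
\end{thm}

In \S\ref{subsec:heights} we recall a Bockstein map $\beta_L:S\to\mathcal{X}(K)\otimes I/I^2$ and the alternating form $h_1:S\times S\to I/I^2$ of the Mazur--Tate height. When $\beta_L=0$, there is also a second derived height $h_2:S\times S\to I^2/I^3$. The condition $\beta_L=0$ holds for all $L$ if $\Sel_p(E^K/\Q)=0$, and for the fields constructed in Theorem \ref{thm:I}.(2) if $r^+r^-=0$. Taking Pfaffians (\S\ref{subsec:pfaffian}) gives the regulator maps
$$\Pf_{h_j}:\textstyle\bigwedge^rS\longrightarrow A_L\otimes I^{j\lfloor r/2\rfloor}/I^{j\lfloor r/2\rfloor+1}\qquad(j=1,2).$$

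\begin{thm}[Main theorem II: the leading term]\label{thm:II}
There is an element $\eta_K\in\bigwedge^rS$, generating a submodule of index $\sqrt{\mathfrak{s}_K}$, such that for every non-anomalous $L$
\begin{align*}
\theta_L&\equiv\pm\Pf_{h_1}(\eta_K)\pmod{I^{\lfloor r/2\rfloor+1}},\\
\theta_L&\equiv\pm\Pf_{h_2}(\eta_K)\pmod{I^{2\lfloor r/2\rfloor+1}}\qquad\text{if }\beta_L=0.
\end{align*}
If $r^+r^-=0$ or $|r^+-r^-|\leq1$, these congruences determine $\eta_K$ up to sign.
\end{thm}
Taking $L=K$, we see that $\eta_K$ is the Gross period when $r=0$ and the Heegner point when $r=1$.

Now fix $E$, $p$ and $N^-$, and let $\mathcal{K}$ be the set of all $K$ as above which give this $N^-$ and satisfy $L(E^K,1)\neq0$. For $K\in\mathcal{K}$, Kolyvagin's theorem gives $r^-=0$. So $r$ is the $p^\infty$-Selmer corank of $E/\Q$, and all the $\eta_K$ lie in the same line $\bigwedge^rS(\Q)$. Let $\Omega^-$ be the absolute value of the imaginary period of $E$, and put
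$$L^{\mathrm{alg}}(E^K)=\sqrt{D_K}\,L(E^K,1)/\Omega^-\in\Q.$$

We say that $(E,N^-)$ is \textbf{of Kohnen type} if $N$ is odd and square-free, $E$ has root number $+1$, and $N^-$ is the product of the primes of split multiplicative reduction. Then $N^-$ is definite. In this case let $\sum c(n)q^n$ be a newform of weight $3/2$ and level $4N$ in Kohnen's plus space which corresponds to $f$ and has rational coefficients.

\begin{thm}[Main theorem III: Gross--Kohnen--Zagier in arbitrary rank]\label{thm:III}\hfill
\begin{enumerate}
\item There is a non-zero $\xi_E\in(\bigwedge^rS(\Q))^{\otimes2}\otimes\Q_p$ such that
$$\eta_K\otimes\eta_K=L^{\mathrm{alg}}(E^K)\cdot\xi_E\qquad\text{for all }K\in\mathcal{K}.$$
\item Suppose that $(E,N^-)$ is of Kohnen type. For $K\in\mathcal{K}$, there is a unique $\eta_K$ for which all the congruences of Theorem \ref{thm:II} hold with the sign $+$. There is a non-zero $\eta_E\in\bigwedge^rS(\Q)\otimes\Q_p$ such that
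$$\eta_K=c(D_K)\cdot\eta_E\qquad\text{for all }K\in\mathcal{K}.$$
\end{enumerate}
\end{thm}
For example, part (2) applies to the rank two curve of conductor $389$ with $p=5$. The conjectures of \cite{Dar92,BD96} involve a square root of the order of $\Sha(E/K)$ and leave its sign open. Part (2) says how the sign of $\eta_K$ changes with $K$.

\begin{cor}[Rationality is independent of $K$]\label{cor:rational}
Suppose that $\Sha(E/\Q)[p^\infty]$ is finite. Let $P_1,\dots,P_r$ be a basis of $E(\Q)$ modulo torsion, and write $\eta_K=z_K\,P_1\wedge\dots\wedge P_r$ with $z_K\in\Z_p$. Then
$$z_K^2/z_{K'}^2=L^{\mathrm{alg}}(E^K)/L^{\mathrm{alg}}(E^{K'})\qquad(K,K'\in\mathcal{K}).$$
In particular, if $z_K^2$ is rational for one $K\in\mathcal{K}$, then it is rational for all of them.
\end{cor}

\begin{rem}[on what is not proved]
One $p$-adic unit, independent of $K$ and $L$, remains undetermined in $\xi_E$. So we do not obtain the full leading term conjecture in rank at least two. Our ranks are Selmer ranks. We also prove nothing about the non-degeneracy of heights along the $\Z_p$-extension itself.
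\end{rem}

\subsection{Remarks on earlier work}
Lower bounds for the order of vanishing go back to \cite{Dar92} in the indefinite case and to \cite{BD05,Kim} in the definite case. The main conjectures over the $\Z_p$-extension are proved in \cite{SU14,BCK21,BLV}, and the Fitting ideals over its layers are determined in \cite{Kim25}. Leading term formulas up to a unit are derived from main conjectures in \cite{AC21,San}. Castella and Sano \cite{CS} approach Darmon's conjectures over ring class fields through an equivariant Heegner point main conjecture. For exact formulas in low rank, see \cite{Dis20}. Kim's higher Gross--Zagier formula \cite{Kim24} compares divisibility indices in any rank.

Theorem \ref{thm:I}.(1) and the existence statement in Theorem \ref{thm:II} belong to this circle of results. We prove them here because we need to follow the unit. The main new statements are Theorem \ref{thm:I}.(2) and Theorem \ref{thm:III}.

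\subsection{The strategy of proof and the structure of this article}
\subsubsection{The strategy}
Following \cite{BD94}, we relax the Selmer group over $L$ at auxiliary primes until it is free over the group ring. It then carries an alternating form, as in the skew-Hermitian organization of Mazur--Rubin \cite{MR05}. The reciprocity laws of \cite{BD05} show that $\theta_L$ is a unit times the Pfaffian of this form. This is a version of Howard's rigidity \cite{How06} over a non-principal ring, and Vatsal's theorem on $\mu$-invariants supplies the cancellation that it requires.

The argument identifies $\eta_K$ modulo $p^n$ with the Gross period of a form obtained by raising the level at $r$ primes, \emph{normalized independently of $K$}. The classical rank zero formulas apply to the newforms of that level. We read them as identities in the Hecke algebra and bring them back to $f$ through a congruence of modular symbols, in the spirit of \cite{Vat99}. Kohnen's formula for a product of two coefficients is used in a related way, for Hida families, in \cite{DT08}.

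For non-vanishing, we express the entries of the alternating form through Frobenius elements in Heisenberg extensions. This idea is familiar from R\'edei symbols and from Smith's governing fields \cite{Smi}.

\subsubsection{The structure}
Theta elements and Pfaffians are recalled in \S\ref{sec:theta}, and the alternating form is constructed in \S\ref{sec:selmer}. The results on level raising that we quote are collected in \S\ref{sec:raising}. We prove the Pfaffian formula in \S\ref{sec:pfaffian} and compute leading terms in \S\ref{sec:leading}. The non-vanishing is proved in \S\ref{sec:supply}, and Theorem \ref{thm:III} in \S\ref{sec:variation}.

\section{Theta elements and Pfaffians}\label{sec:theta}
\subsection{Construction of the theta elements}\label{subsec:theta}
For a square-free $m$ prime to $N$, let $X_m$ be the Shimura set or the Shimura curve of discriminant $N^-m$ and level $N^+$, according as $N^-m$ is definite or indefinite.

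If $N^-$ is definite, fix an eigenfunction $\phi:X_1\to\Z_p$ which corresponds to $f$ and is non-zero modulo $p$. If $N^-$ is indefinite, fix a map $\pi:\mathrm{Jac}(X_1)\to E$ which is surjective on $p$-adic Tate modules, and a good prime $q_0$ with $a_{q_0}\not\equiv q_0+1\pmod p$. For $x\in X_1(F)$ we then put
\begin{equation}\label{eq:degree0}
\phi(x)=(a_{q_0}-q_0-1)^{-1}\,\pi\big((T_{q_0}-q_0-1)x\big)\in E(F)\otimes\Z_p.
\end{equation}
These choices do not involve $K$.

Let $L$ be non-anomalous of conductor $c$. Then $\ord_p(c)\neq1$, and each prime $q\neq p$ dividing $c$ satisfies $q\,\|\,c$ and $q\equiv\chi_K(q)\pmod p$. Define $e_c$ multiplicatively by $e_q=a_q-1-\chi_K(q)$ for any prime $q$, and
$$e_{p^2}=a_pe_p-(p-\chi_K(p)),\qquad e_{p^{k+1}}=a_pe_{p^k}-pe_{p^{k-1}}\quad(k\geq2).$$
For $q\mid c$ with $q\ne p$, the order $\#E(k_v)$ at $v\mid q$ is congruent to $-e_q$ or $-e_q^2$ modulo $p$. Also $e_{p^2}\equiv(a_p-1)(a_p-\chi_K(p))$. Hence $e_c$ is a $p$-adic unit.

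Let $\mathcal{O}_c\subset K$ be the order of conductor $c$ and $w_c=\#\mathcal{O}_c^\times/2$. Let $x_c$ be a Gross point or a Heegner point of conductor $c$. We define
$$\theta_L=\theta_L(\phi)=\frac1{w_ce_c}\sum_{\sigma\in\Pic(\mathcal{O}_c)}\phi(\sigma^{-1}x_c)\otimes\sigma|_L .$$
Two choices of $x_c$ differ by $\Pic(\mathcal{O}_c)$ and Atkin--Lehner involutions. So $\theta_L$ is well defined up to $\pm G$, and up to $G$ if $\phi$ is invariant under these involutions. We use the same definition on every $X_m$, and put $Z_K=w_1^{-1}\sum_{\sigma\in\Pic(\mathcal{O}_K)}\sigma x_1$.

\begin{lem}[Norm relations]\label{lem:norm}
For non-anomalous $L\subset L'$ and compatible special points, $\theta_{L'}$ projects to $\mathcal{E}\theta_L$, where $\mathcal{E}\in\Z_p[G]$ has augmentation $1$ and depends on $\phi$ only through the $a_q$. In particular, the augmentation of $\theta_L$ is $\phi(Z_K)$.
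\end{lem}
\begin{proof}
We use the trace relations of \cite[\S2.4]{BD96}. Adding a prime $q$ to a conductor prime to $q$ multiplies the sum, weighted by $w_c^{-1}$, by $a_q-\sigma_{\mathfrak q}-\sigma_{\mathfrak q}^{-1}$ if $q$ splits and by $a_q$ if $q$ is inert. The augmentation of this factor is $e_q$.

Let $\vartheta_k$ be the weighted sum of conductor $c_0p^k$, with $p\nmid c_0$, taken over the $p$-part of the Picard group. For $k\geq 1$, the element $\vartheta_{k+1}$ projects to $a_p\vartheta_k-\nu\vartheta_{k-1}$, where $\nu$ is the sum over lifts. Hence $\vartheta_2$ projects to a multiple of $\vartheta_0$ by an element of augmentation $e_{p^2}$, which is a unit. By induction on $k\geq2$, the element $\vartheta_{k-1}$ is a multiple of the projection of $\vartheta_k$, so $\nu\vartheta_{k-1}$ is a multiple of $\vartheta_k$. Thus $\vartheta_{k+1}$ projects to a multiple of $\vartheta_k$ by an element of augmentation $e_{p^{k+1}}/e_{p^k}$.
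\end{proof}

\subsection{Pfaffians}\label{subsec:pfaffian}
Let $b$ be an alternating form on a free module $W$ of rank $d$, with values in a commutative ring. For $w_1,\dots,w_d\in W$, put $B=(b(w_i,w_j))$ and
$$\Pf_b(w_1\wedge\dots\wedge w_d)=\begin{cases}\Pf(B)&\text{if $d$ is even,}\\ \sum_i(-1)^{i-1}w_i\otimes\Pf(B_{\hat\imath})&\text{if $d$ is odd.}\end{cases}$$
Here $B_{\hat\imath}$ is obtained by deleting the $i$-th row and column. This defines a linear map on $\bigwedge^dW$. For odd $d$, its values lie in the radical of $b$. We write $B_{(k)}$ for the matrix obtained by deleting the first $k$ rows and columns. The empty Pfaffian is $1$.

\begin{lem}\label{lem:pf}
Let $d\geq2$ be even, and let $x$ be a row vector with $x_1=0$ and $xB=(y,0,\dots,0)$. Then $x_2\Pf(B)=-y\Pf(B_{(2)})$.
\end{lem}
\begin{proof}
The Pfaffian adjugate $\widetilde B$ satisfies $B\widetilde B=\Pf(B)\cdot1$ and $\widetilde B_{12}=-\Pf(B_{(2)})$. Take the second coordinate of $xB\widetilde B$.
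\end{proof}

\section{Galois cohomology and Selmer groups}\label{sec:selmer}
Fix $n\geq1$ and a non-anomalous $L$. Put $M=E[p^n]$ and $R=(\Z/p^n)[G]$. We also write $I$ for the augmentation ideal of $R$.

\subsection{Admissible primes}
As in \cite{BD05}, a prime $\ell\nmid6Np$ is \textbf{$n$-admissible} if it is inert in $K$, if $\ell^2\not\equiv1\pmod p$, and if $a_\ell\equiv\epsilon_\ell(\ell+1)\pmod{p^n}$ for a sign $\epsilon_\ell$. Over $K_\ell=\Q_{\ell^2}$ we have $M\simeq\Z/p^n\oplus\mu_{p^n}$. Accordingly $\HH^1(\Q_{\ell^2},M)$ is the sum of a finite part and an ordinary part. Both are free of rank one and isotropic for the Tate pairing, and $\Gal(\Q_{\ell^2}/\Q_\ell)$ acts on both by $\epsilon_\ell$. The finite part is the Kummer image. We fix dual bases of the two parts, independently of $K$, and call the resulting coordinates $v_\ell$ and $\partial_\ell$.

The prime $\ell$ splits completely in $L/K$. As $\#G$ is odd, exactly one place of $L$ above $\ell$ is fixed by $\tau$. Localizing at this place, we extend $v_\ell$ to the $R$-linear map
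$$\HH^1(L,M)\to R,\qquad x\mapsto\sum_{\sigma\in G}v_\ell(\sigma^{-1}x)\sigma,$$
and we extend $\partial_\ell$ in the same way. These maps are compatible with corestriction, and
\begin{equation}\label{eq:tau}
v_\ell(\tau x)=\epsilon_\ell v_\ell(x)^*,\qquad\partial_\ell(\tau x)=\epsilon_\ell\partial_\ell(x)^*.
\end{equation}

\subsection{The freeness of relaxed Selmer groups}
Let $\Sigma=\{\ell_1,\dots,\ell_d\}$ be a non-empty ordered set of $n$-admissible primes. We abbreviate $v_{\ell_i},\partial_{\ell_i},\epsilon_{\ell_i}$ to $v_i,\partial_i,\epsilon_i$. Let $U(L)\subset\HH^1(L,M)$ consist of the classes which satisfy the Kummer condition at all places outside $\Sigma$. Let $\Sel_\Sigma\subset\HH^1(K,E[p])$ be defined by the ordinary condition at $\Sigma$ and the Kummer condition elsewhere.

\begin{defn}[Core sets]
We call $\Sigma$ a \textbf{core set} if $\Sel_\Sigma=0$. A core set is \textbf{adapted} if $(v_1,\dots,v_r):S/p^n\to(\Z/p^n)^r$ is an isomorphism.
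\end{defn}

For a non-zero $x\in\HH^1(K,E[p])$, there are infinitely many $n$-admissible $\ell$ with $v_\ell(x)\neq0$ \cite[Theorem 3.2]{BD05}. If $x\in\Sel_\Sigma$ and $\ell\notin\Sigma$ is such a prime, then global reciprocity against $x$ shows that $\Sel_{\Sigma\cup\{\ell\}}$ is the kernel of $v_\ell$ on $\Sel_\Sigma$. So every $\Sigma$ is contained in a core set. As $S/p$ embeds in $\HH^1(K,E[p])$, adapted core sets exist.

\begin{prop}[cf.\ {\cite[Theorem 3.2]{BD94}}]\label{prop:free}
If $\Sigma$ is a core set, then $v=(v_i):U(L)\to R^d$ is an isomorphism.
\end{prop}
\begin{proof}
By (H1) we have $E(L)[p]=0$, so $\HH^1(K,M)=\HH^1(L,M)^G$. We claim that $\HH^1(L_w/K_u,E(L_w))=0$ for every place $w\mid u$.

If $u$ is unramified, this holds because the component group has order prime to $p$, by (H2) and $p\geq5$. If $u\nmid p$ is ramified, then $E(L_w)$ is uniquely $p$-divisible because $L$ is non-anomalous. If $u\mid p$, it follows by Tate duality from the surjectivity of the norm at an ordinary non-anomalous prime \cite[\S4]{Maz72}.

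Hence $U(L)^G=U(K)$. So the $G$-invariant $p$-torsion of $\ker v$ is $\Sel_\Sigma=0$, and $v$ is injective. By Poitou--Tate duality, the image of $U(L)$ in $\bigoplus_{w\mid\Sigma}\HH^1(L_w,M)\simeq R^{2d}$ is its own orthogonal complement. Thus $\#U(L)\geq\#R^d$.
\end{proof}

From now on $\Sigma$ is a core set. Let $\mathbf e_1,\dots,\mathbf e_d$ be the basis of $U(L)$ with $v_j(\mathbf e_i)=\delta_{ij}$. It is compatible with corestriction, and $\tau\mathbf e_i=\epsilon_i\mathbf e_i$ by \eqref{eq:tau}. Define an $R$-bilinear form on $U(L)$, and its matrix, by
$$\langle x,y\rangle=\sum_i\epsilon_i\,\partial_i(x)v_i(y),\qquad B_L=(\langle\mathbf e_i,\mathbf e_j\rangle)=(\epsilon_j\partial_j\mathbf e_i).$$

\begin{lem}\label{lem:alternating}
The form is alternating, its radical is $\Sel_{p^n}(E/L)$, and $\langle\tau x,\tau y\rangle=\langle x,y\rangle^*$.
\end{lem}
\begin{proof}
Global reciprocity for $x$ and all conjugates of $y$ gives
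$$\sum_i\big(\partial_i(x)v_i(y)^*+v_i(x)\partial_i(y)^*\big)=0.$$
Therefore $\partial_j\mathbf e_i=-(\partial_i\mathbf e_j)^*$, and this equals $-\epsilon_i\epsilon_j\partial_i\mathbf e_j$ by \eqref{eq:tau}. So $B_L$ is alternating. The radical is the common kernel of the $\partial_i$, and the last formula follows from \eqref{eq:tau}.
\end{proof}
By duality, $\mathcal{X}(L)/p^n$ is the cokernel of the adjoint of $B_L$.

\subsection{Derived heights}\label{subsec:heights}
Take $n$ so large that $p^nI\subset I^{r+3}$ in $\Z_p[G]$. Then the groups $I^k/I^{k+1}$ with $1\leq k\leq r+2$ are the same for $\Z_p[G]$ and for $R$.

For $P\in S$, choose $\widetilde P\in U(L)$ whose corestriction is $P\bmod p^n$. It is unique modulo $IU(L)$, and $\langle\widetilde P,U(L)\rangle\subset I$. So $\langle\widetilde P,\cdot\rangle$ defines an element of $U(K)^\vee\otimes I/I^2$. Its image
$$\beta_L(P)\in\mathcal{X}(K)\otimes I/I^2=\mathrm{coker}\big(U(K)\to U(K)^\vee\big)\otimes I/I^2$$
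does not depend on the lift. Moreover, $\beta_L(P)=0$ if and only if some lift satisfies $\langle\widetilde P,U(L)\rangle\subset I^2$. For $j=1$, and for $j=2$ when $\beta_L=0$, we put
$$h_j(P,Q)=\langle\widetilde P,\widetilde Q\rangle\bmod I^{j+1},$$
using lifts which pair with $U(L)$ into $I^j$. This does not depend on the lifts. Enlarging $\Sigma$ and reducing $n$ respect the form, so $\beta_L$ and $h_j$ do not depend on $\Sigma$ or $n$ either. This is the construction of \cite{BD94}. On points, $h_1(P,Q)$ is the Mazur--Tate pairing of $P$ and $\tau Q$ up to sign.

Since $*$ acts by $-1$ on $I/I^2$, we have
\begin{equation}\label{eq:even}
x\in I\text{ and }x^*=x\quad\Longrightarrow\quad x\in I^2.
\end{equation}
Using lifts which are $\tau$-eigenvectors, we find that $\beta_L(S^+)\subset\mathcal{X}(K)^-\otimes I/I^2$. In particular $\beta_L=0$ if $\Sel_p(E^K/\Q)=0$.

\section{Level raising and explicit reciprocity laws}\label{sec:raising}
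In this section $m$ is a square-free product of $n$-admissible primes.

\subsection{Level raising mod $p^n$}
The following theorem is due to Bertolini--Darmon \cite[\S\S5--9]{BD05}, with the refinements of \cite{PW11,CH15}. See also \cite[\S\S9--12]{Kim}, \cite[\S\S3--6]{Zha14} and \cite{BLV}.

\begin{thm}[Level raising and reciprocity]\label{thm:raising}\hfill
\begin{enumerate}
\item Let $N^-m$ be definite. There is a function $\phi_m:X_m\to\Z/p^n$, non-zero modulo $p$, with Hecke eigenvalues $a_q$ at $q\nmid m$ and $\epsilon_\ell$ at $\ell\mid m$. The localization of $\Z_p[X_m]$ at the corresponding maximal ideal is a cyclic Hecke module.
\item Let $N^-m$ be indefinite. There is a $G_\Q$-equivariant surjection from the $p$-adic Tate module of $\mathrm{Jac}(X_m)$ to $M$, with the same eigenvalues. Composed with the Kummer map and the degree zero correction of \eqref{eq:degree0}, it gives maps $\delta_m:X_m(F)\to\HH^1(F,M)$.
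\item (First law) Let $N^-m$ be indefinite and $\ell\mid m$. The components of $X_m$ modulo $\ell$ are indexed by $X_{m/\ell}\times\Z/2$. There is a constant $C\in(\Z/p^n)^\times$ such that
$$\partial_\ell\delta_m(x)=C\,\epsilon_\ell^{\,i}\,\phi_{m/\ell}(b)$$
for all $x\in X_m(\Q_{\ell^2})$ which reduce to a smooth point of the component $(b,i)$.
\item (Second law) Let $N^-m$ be indefinite, and let $\ell\nmid m$ be $n$-admissible. The supersingular points of $X_m$ modulo $\ell$ are indexed by $X_{m\ell}$. There is a constant $C'\in(\Z/p^n)^\times$ such that
$$v_\ell\delta_m(x)=C'\phi_{m\ell}(\bar x)$$
for all $x\in X_m(\Q_{\ell^2})$ with supersingular reduction $\bar x$.
\item In (3) and (4), Heegner points go to Gross points of the same conductor, compatibly with the action of the Picard group. The images under $\delta_m$ of traces of Heegner points to $L$ are ordinary at the primes of $m$ and satisfy the Kummer condition of $E$ at all other places.
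\end{enumerate}
\end{thm}

\begin{rem}\label{rem:independent}
The reciprocity laws are often stated only for Heegner points and only up to a unit. What the proofs establish is (3) and (4), that is, the identification of a functional on the component group or on the supersingular divisors with a quaternionic eigenform; see \cite[\S\S10.1 and 10.3]{Kim}. This happens before a Heegner point is chosen. So \emph{the constants $C$ and $C'$ do not depend on $K$}. The factor $\epsilon_\ell^{\,i}$ reflects that Frobenius exchanges $(b,0)$ and $(b,1)$.

Some of the references use level $N^+p$, which makes no difference under (H3) \cite[Lemma 5.3]{CH15}. They impose the ordinary condition at $pN^-$ and the unramified condition at $N^+$. Under (H2) and (H3) these are the Kummer conditions. At the tamely ramified places of $L$, the local cohomology of $M$ is zero.
\end{rem}

\subsection{Two non-vanishing results}
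Let $K_\infty$ be the anticyclotomic $\Z_p$-extension of $K$. When $N^-m$ is definite, $\phi_m\bmod p$ is, up to a scalar, the reduction of the eigenfunction attached to an ordinary newform of level $Nm$.

\begin{thm}\label{thm:nonvanishing}
Let $N^-m$ be definite.
\begin{enumerate}
\item (Vatsal \cite{Vat03}; see also \cite[Theorem C]{CH18}) The theta element of $\phi_m$ over $K_\infty$ is non-zero modulo $p$.
\item (Skinner--Urban \cite{SU14}, W.~Zhang \cite[Theorems 5.2, 6.4 and 7.1]{Zha14}; see also \cite[\S3]{BCK21}) If the primes of $m$ form a core set, then $\phi_m(Z_K)$ is a unit.
\end{enumerate}
\end{thm}
Part (2) is the $p$-part of the Birch and Swinnerton-Dyer formula over $K$ for a newform with trivial Selmer group. Condition (H2) implies Hypothesis $\spadesuit$ of \cite{Zha14}.

\section{The Pfaffian formula}\label{sec:pfaffian}
\subsection{Normalization}
Let $\Sigma$ be a core set, and put $m_k=\ell_1\cdots\ell_k$ for $0\leq k\leq d$. We call $k$ definite or indefinite when $N^-m_k$ is. Let $k_0\in\{0,1\}$ be the first definite index.

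At $k=0$ we take the reduction of $\phi$. We then scale the maps $\phi_{m_k}$ and $\delta_{m_k}$ one after another, so that the constants $C$ and $C'$ linking consecutive indices are $1$. By Remark \ref{rem:independent},
\begin{equation}\label{eq:independent}
\phi_{m_k}\text{ depends only on $\phi$, $n$ and }\ell_1,\dots,\ell_k,\text{ and not on }K.
\end{equation}

Put $\mathcal{G}=\Gal(LK_\infty/K)$ and $\Lambda=(\Z/p^n)[[\mathcal{G}]]$. All finite layers of $LK_\infty$ are non-anomalous by (H3). In the limit we obtain a free $\Lambda$-module $U$ with basis $\mathbf e_i$ and an alternating matrix $B$ lifting $B_L$.

By Lemma \ref{lem:norm}, the theta elements and Heegner classes of the layers above $L$ become norm compatible after multiplication by units which do not depend on $k$. This gives $\lambda_k\in\Lambda$ lifting $\theta_L(\phi_{m_k})$ for definite $k$. For indefinite $k$ it gives $\kappa_k\in U$ lifting the class of $(w_ce_c)^{-1}\mathrm{Tr}(x_c)$ over $L$. By Theorem \ref{thm:raising}, for indefinite $k$ we have
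\begin{equation}\label{eq:laws}
\begin{gathered}
v_i(\kappa_k)=0\ \ (i\leq k),\qquad\partial_i(\kappa_k)=0\ \ (i>k),\\
\partial_k(\kappa_k)\doteq\lambda_{k-1},\qquad v_{k+1}(\kappa_k)\doteq\lambda_{k+1},
\end{gathered}
\end{equation}
whenever the indices are in range. Here $\doteq$ denotes equality up to $\pm\mathcal{G}$.

\begin{rem}[on signs]\label{rem:signs}
Suppose that $(E,N^-)$ is of Kohnen type and $\epsilon_1=\dots=\epsilon_r=1$. On the eigenfunctions in question, the Atkin--Lehner involution at $q$ acts as $U_q$ if $q$ divides the discriminant and as $-U_q$ if $q\mid N^+$. So $\phi_{m_k}$ is invariant under all these involutions for definite $k\leq r$. The factor $\epsilon_\ell^{\,i}$ in the first law is also trivial. Hence the relations \eqref{eq:laws} with $k<r$ hold up to $\mathcal{G}$ alone.
\end{rem}

\subsection{Theta elements are Pfaffians}
\begin{prop}\label{prop:pfaffian}
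The index $d$ is definite. For every definite $k$, there is a unit $u_k\in\Lambda^\times$ such that
$$\lambda_k=u_k\Pf(B_{(k)}),\qquad\text{and}\qquad u_{k+2}\doteq-\epsilon_{k+1}u_k\quad\text{if }k<d.$$
If $N^-$ is indefinite, then $\kappa_0=u_1\Pf(\mathbf e_1\wedge\dots\wedge\mathbf e_d)$.
\end{prop}
\begin{proof}
The ring $\Lambda$ is Cohen--Macaulay with a unique minimal prime $\mathfrak P$, and $\Lambda/\mathfrak P=\F_p[[\Gal(K_\infty/K)]]$. So every element outside $\mathfrak P$ is a non-zero-divisor.

Let $k$ be definite. By Theorem \ref{thm:nonvanishing}.(1) and Lemma \ref{lem:norm}, we have $\lambda_k\notin\mathfrak P$. For each $i>k$, consider the Heegner class of $X_{m_k\ell_i}$ in $U$. It lies in the span of $\mathbf e_{k+1},\dots,\mathbf e_d$. It is killed by $\partial_j$ for $j>k$ with $j\neq i$, and its image under $\partial_i$ is a unit times $\lambda_k$. Hence $\det B_{(k)}$ divides a power of $\lambda_k$. It follows that $d-k$ is even and that $\Pf(B_{(k)})$ is a non-zero-divisor.

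By Theorem \ref{thm:nonvanishing}.(2), the element $u_d=\lambda_d$ is a unit. For definite $k<d$, apply Lemma \ref{lem:pf} to $B_{(k)}$ and the coordinates of $\kappa_{k+1}$. By \eqref{eq:laws} we get
$$\lambda_{k+2}\Pf(B_{(k)})\doteq-\epsilon_{k+1}\lambda_k\Pf(B_{(k+2)}).$$
Substitute $\lambda_{k+2}=u_{k+2}\Pf(B_{(k+2)})$ and cancel this Pfaffian. The assertions on $u_k$ follow by downward induction.

If $N^-$ is indefinite, then $\kappa_0$ and $u_1\Pf(\mathbf e_1\wedge\dots\wedge\mathbf e_d)$ both lie in the radical. After multiplying $\lambda_1$ by an element of $\pm\mathcal{G}$, they have the same first coordinate. They are equal because $\det B_{(1)}$ is a non-zero-divisor.
\end{proof}

In the indefinite case we pass from $\kappa_0$ to $\theta_L$ as follows. The $\Z/p^n$-module $S(L)/p^n$ is free, hence a direct summand of $U(L)$. If $y=\sum x_iw_i$ in an $R$-basis $(w_i)$ of $U(L)$, then
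$$\sum_\sigma\sigma^{-1}y\otimes\sigma=\sum_i\sum_\sigma\sigma^{-1}w_i\otimes\sigma x_i.$$
This lies in $U(L)\otimes I^k$ if and only if all $x_i$ lie in $I^k$. In that case it is congruent to $\sum_i\mathrm{cores}(w_i)\otimes x_i$ modulo $I^{k+1}$. With this understood, in both cases we have
\begin{equation}\label{eq:main}
\theta_L=u_{k_0}\Pf(\mathbf e_1\wedge\dots\wedge\mathbf e_d)\pmod{p^n}.
\end{equation}

\begin{rem}[Fitting ideals]
In the definite case, $\det B_L$ generates the Fitting ideal of $\mathcal{X}(L)/p^n$, and $\Pf(B_L)^*=\pm\Pf(B_L)$. Letting $n$ grow in \eqref{eq:main}, we see that $\theta_L\theta_L^*$ generates $\mathrm{Fitt}_{\Z_p[G]}\mathcal{X}(L)$. This is the statement conjectured in \cite{Kim}, with equality, for non-anomalous $L$.
\end{rem}

\section{The leading term}\label{sec:leading}
Fix a basis $P_1,\dots,P_r$ of $S$ consisting of $\tau$-eigenvectors. Let $n$ be large, let $\Sigma$ be adapted, and put $V=(v_i(P_a))_{1\leq a,i\leq r}$. For any lifts $\widetilde P_a$, the elements
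\begin{equation}\label{eq:basis}
\widetilde P_1,\dots,\widetilde P_r,\mathbf e_{r+1},\dots,\mathbf e_d
\end{equation}
form a basis of $U(L)$. Their wedge product is $\mathbf e_1\wedge\dots\wedge\mathbf e_d$ times a unit congruent to $\det V$ modulo $I$. Their Gram matrix has the shape
\begin{equation}\label{eq:gram}
\begin{pmatrix}H&J\\-{}^tJ&(B_L)_{(r)}\end{pmatrix},\qquad H\equiv0,\quad J\equiv0\pmod I.
\end{equation}
For $L=K$, the cokernel of this matrix is $\mathcal{X}(K)/p^n$. So the cokernel of $(B_K)_{(r)}$ is $\mathcal{X}(K)_{\mathrm{tors}}$. Therefore $d-r$ is even, the index $r$ is definite, and $\Pf((B_K)_{(r)})$ has the valuation of $\sqrt{\mathfrak{s}_K}$. In particular, $r$ has the parity stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:I}.(1)]
Choose the lifts to be $\tau$-eigenvectors. Consider the $\max(r^+,r^-)$ indices belonging to the larger eigenspace of $S$. Every entry of \eqref{eq:gram} involving one of them lies in $I$. Every entry involving two of them lies in $I^2$, by Lemma \ref{lem:alternating} and \eqref{eq:even}. Each monomial of the Pfaffian uses all of these indices if $d$ is even, and all but at most one if $d$ is odd. So it lies in $I^\rho$. Apply \eqref{eq:main} and let $n$ tend to infinity.
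\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:II}, existence]
For each large $n$, choose an adapted $\Sigma$ and put
\begin{equation}\label{eq:eta}
\eta_{K,n}=(-1)^{\lfloor r/2\rfloor}\,\frac{\phi_{m_r}(Z_K)}{\det V}\;P_1\wedge\dots\wedge P_r\ \in\ \textstyle\bigwedge^rS/p^n.
\end{equation}
This does not involve $L$. Taking augmentations in Proposition \ref{prop:pfaffian} gives
\begin{equation}\label{eq:aug}
u_{k_0}(1)\,\Pf((B_K)_{(r)})=\pm(-1)^{\lfloor r/2\rfloor}\phi_{m_r}(Z_K),
\end{equation}
where $u(1)$ denotes the augmentation of $u$. So $\eta_{K,n}$ has index $\sqrt{\mathfrak{s}_K}$. Let $\eta_K$ be the limit of a convergent subsequence.

Fix $L$. Let $j=1$, or let $j=2$ if $\beta_L=0$. Choose the lifts so that $H$ and $J$ have entries in $I^j$. Consider a monomial in the Pfaffian of the basis \eqref{eq:basis} which contains $i>0$ entries of $J$. It contains at least $(2\lfloor r/2\rfloor-i)/2$ entries of $H$, so it lies in $I^{j\lfloor r/2\rfloor+1}$. The other monomials add up to
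$$\Pf_{h_j}(P_1\wedge\dots\wedge P_r)\cdot\Pf((B_K)_{(r)})\pmod{I^{j\lfloor r/2\rfloor+1}}.$$
By \eqref{eq:main} and \eqref{eq:aug}, we obtain $\theta_L\equiv\pm\Pf_{h_j}(\eta_{K,n})$ modulo $p^n$ and $I^{j\lfloor r/2\rfloor+1}$. Now pass to the limit.
\end{proof}

\begin{rem}\label{rem:plus}
If $r^-=0$, then $\epsilon_1=\dots=\epsilon_r=1$ by \eqref{eq:tau}. If moreover $(E,N^-)$ is of Kohnen type, then Remark \ref{rem:signs} shows that the sign in \eqref{eq:aug} is $+$. So the congruences hold with the sign $+$ for every $L$.
\end{rem}

\section{The supply of ring class fields}\label{sec:supply}
\subsection{Prescribing a first order deformation}
The next proposition says that the symmetries of Lemma \ref{lem:alternating} are the only constraints on the derivative of $B_L$ in a new tame direction.

\begin{prop}\label{prop:chebotarev}
Let $\Sigma$ be a core set and let $L$ be non-anomalous. Let $\Theta$ be an alternating $d\times d$ matrix over $R$ with $\Theta_{ij}^*=-\epsilon_i\epsilon_j\Theta_{ij}$. For infinitely many primes $q$, there is a non-anomalous cyclic extension $K_q/K$ of degree $p^n$ and conductor $q$, totally ramified above $q$, with a generator $\gamma$ of its Galois group such that
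$$B_{LK_q}\equiv B_L+(\gamma-1)\Theta\pmod{(\gamma-1)^2}.$$
\end{prop}

\begin{proof}
\emph{Step 1: cochains.} Let $\mathbb{M}_i$ be $M\otimes R$, where $G_K$ acts as in Shapiro's lemma and $\tau$ acts by $\epsilon_i(\tau\otimes*)$. Then $\mathbf e_i$ is represented by a cocycle $x_i:G_\Q\to\mathbb{M}_i$. For $i<j$, put
$$R_{ij}=\{a\in R:a^*=-\epsilon_i\epsilon_ja\}.$$
This is a direct summand of $R$ over $\Z/p^n$. Combine the Weil pairing with $(a,b)\mapsto ab^*$ and project to $R_{ij}$. We obtain a $G_\Q$-equivariant pairing
$$(\ ,\ ):\mathbb{M}_i\times\mathbb{M}_j\to R_{ij}\otimes\mu_{p^n}\otimes\chi_K .$$

The class of $x_i\cup x_j$ lies in $R_{ij}\otimes\mathrm{Br}(K)[p^n]^{\tau=-1}$. Its local invariants outside $\Sigma$ vanish because Kummer images are isotropic. Those at $\Sigma$ vanish because these primes are inert, so that $\tau$ acts trivially on their local Brauer groups. Hence $x_i\cup x_j=dz_{ij}$ for a continuous cochain $z_{ij}$.

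Let $F/\Q$ be a finite Galois extension through which the modules, the $x_i$ and the $z_{ij}$ factor. Let $\mathcal{S}$ be a finite set of primes containing $\Sigma$, the divisors of $Np$ and the primes ramified in $F$. We take it so large that $\mathcal{O}_{K,\mathcal{S}}$ is principal. Put
$$F_1=L\big(\mu_{p^n},(\mathcal{O}_{K,\mathcal{S}}^\times)^{1/p^n}\big),\qquad F_2=F_1(M).$$
The image of $G_\Q$ in $\mathrm{Aut}(M)$ contains the perfect group $\mathrm{SL}_2(\Z/p^n)$, and $F_1/\Q$ is solvable. So there is an element $\sigma_0\in G_{F_1}$ which acts on $M$ as $-1$. For $\sigma\in G_{F_2}\sigma_0$, put
$$\Phi_{ij}(\sigma)=z_{ij}(\sigma)+\tfrac12\big(x_i(\sigma),x_j(\sigma)\big)\in R_{ij}\otimes\mu_{p^n}.$$

\emph{Step 2: the derivative is $\Phi(\mathrm{Frob}_q)$.} Let $q\notin\mathcal{S}$ have a Frobenius element $\sigma\in G_{F_2}\sigma_0$. Then $q$ splits completely in $F_1$. Choose a surjection $(\mathcal{O}_K/q)^\times\to\Z/p^n$ on which $\tau$ acts by $-1$. It kills the $\mathcal{S}$-units. So it defines a ring class character $\chi$ of conductor $q$ in whose field all places above $\mathcal{S}$ split completely. Let $K_q$ be this field, and let $\chi(\gamma)=1$. The extension is non-anomalous because $\#E(\F_q)\equiv4\pmod p$.

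Extend $\chi$ to a cocycle $G_\Q\to(\Z/p^n)\otimes\chi_K$ with $\chi(\tau)=0$. It vanishes on a decomposition group at each prime of $\mathcal{S}$. At $\Sigma$, we take the one belonging to the place fixed by $\tau$.

Put $t=\gamma-1$. Modulo $t^2$, the class $\mathbf e_i$ over $LK_q$ is represented by $x_i+tx_i'$ with $dx_i'=\mp\chi\cup x_i$, where the sign depends only on the convention in Shapiro's lemma. Thus
$$w=x_i'\cup x_j\mp\chi\cup z_{ij}$$
is a $2$-cocycle of $G_\Q$ with values in $R_{ij}\otimes\mu_{p^n}$. We compute its local invariants.
\begin{itemize}
\item Outside $\mathcal{S}\cup\{q\}$, it is unramified, and the invariant is zero.
\item At $\mathcal{S}\setminus\Sigma$, it is a cup product of two Kummer classes, and the invariant is zero.
\item At $\ell_k$, the cochain $x_i'$ is a cocycle with $v_k(x_i')=0$, while $v_k(x_j)=\delta_{jk}$. The invariant is $\frac12\delta_{jk}\partial_j(x_i')$.
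\item At $q$, Frobenius acts on $\mathbb{M}_i$ as $-1$, so $\HH^1(\Q_q,\mathbb{M}_i)=0$. Locally $x_i=d\xi$ with $\xi=-x_i(\sigma)/2$, and $x_i'\mp\chi\cup\xi$ is a coboundary. Hence $w$ is cohomologous to $\pm\chi\cup(\xi\cup x_j-z_{ij})$. The second factor is the unramified homomorphism with value $-\Phi_{ij}(\sigma)$ at Frobenius.
\end{itemize}
The invariants add up to zero, and $\chi$ is surjective on inertia at $q$. Therefore
$$\partial_j(x_i')=\iota(\Phi_{ij}(\sigma))\qquad(i<j)$$
for an isomorphism $\iota:\mu_{p^n}\to\Z/p^n$ independent of $i$ and $j$. Scaling $\chi$ by a unit, we may assume that $\iota$ is an isomorphism fixed in advance. The coefficient of $t$ in $(B_{LK_q})_{ij}$ is $\epsilon_j\partial_j(x_i')$. By the Chebotarev density theorem for $FF_2$, it remains to show that $(\Phi_{ij})_{i<j}$ takes every value on $G_{F_2}\sigma_0$.

\emph{Step 3: surjectivity.} We first claim that the homomorphism $(x_i):G_{F_2}\to(M\otimes R)^d$ is surjective. Its image is stable under $G_K$, and the image of $G_K$ additively spans $\mathrm{End}_R(M\otimes R)$. If the map were not surjective, some non-trivial $\F_p$-linear combination of the images of the $\mathbf e_i$ in $\HH^1(K,E[p])$ would vanish on $G_{F_2}$. But $\sigma_0$ is central in $\Gal(F_2/K)$ and acts as $-1$, so $\HH^1(F_2/K,E[p])=0$. The combination would then be zero, which contradicts $v_j(\mathbf e_i)=\delta_{ij}$.

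Let $g,g'\in G_{F_2}$. The $x_i$ vanish on the commutator $[g,g']$, and the equation $dz_{ij}=x_i\cup x_j$ gives
$$\Phi_{ij}([g,g']\sigma)=\Phi_{ij}(\sigma)-\big(x_i(g),x_j(g')\big)+\big(x_i(g'),x_j(g)\big).$$
Given $i<j$, choose $g$ so that only $x_i(g)$ is non-zero, and $g'$ so that only $x_j(g')$ is non-zero. This changes $\Phi_{ij}$ by an arbitrary amount and leaves the other $\Phi_{kl}$ with $k<l$ unchanged. So every value is attained.
\end{proof}

\subsection{Non-vanishing of the leading term}
\begin{proof}[Proof of Theorem \ref{thm:I}.(2)]
The argument is symmetric in the two signs, so assume $r^+\geq r^-$. Take $n$ large in terms of $e$, and let $\Sigma$ be adapted. Use the basis \eqref{eq:basis} with $\widetilde P_a=\sum_iv_i(P_a)\mathbf e_i$. The change of basis is constant and respects $\tau$, so Proposition \ref{prop:chebotarev} holds in this basis too. Divide the indices into four blocks:
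\begin{itemize}
\item $\mathcal{A}$ consists of $r^+-r^-$ of the indices of $S^+$, and $\mathcal{B}$ of the other $r^-$;
\item $\mathcal{C}$ consists of the indices of $S^-$, and $\mathcal{D}$ of the indices greater than $r$.
\end{itemize}
If $r$ is odd, discard one index of $\mathcal{A}$; we then compute the coefficient of the corresponding basis vector in the Pfaffian. In both cases $\#\mathcal{A}$ is even and $\#\mathcal{A}+r^-=\rho$.

Apply Proposition \ref{prop:chebotarev} to $K$ and $\Theta=0$. We obtain a field $L_1$ of conductor $q_1$ and a generator $\gamma_1$. Put $t_1=(\gamma_1-\gamma_1^{-1})/2$, so that $t_1^*=-t_1$. The rows $\mathcal{A},\mathcal{B},\mathcal{C}$ of the Gram matrix are divisible by $t_1^2$. Write its $\mathcal{AA}$-block as $t_1^2Q_1$ modulo $t_1^3$, with $Q_1$ constant and alternating.

Modulo $p$, write $Q_1=Q_1'\oplus0$ in a suitable basis, with $Q_1'$ non-degenerate. Choose a constant alternating matrix $Q$ which reduces to $0\oplus Q'$ in that basis, with $Q'$ non-degenerate. For any alternating $Q_2$, the polynomial
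$$\mathcal{P}(x)=x^{r^-}\Pf(Q_1+xQ+x^2Q_2)$$
has degree at most $\rho$. It is non-zero modulo $p$, because its lowest coefficient modulo $p$ is a unit times $\Pf(Q_1')\Pf(Q')$.

Now apply Proposition \ref{prop:chebotarev} to $L_1$. Let $\Theta$ have $\mathcal{AA}$-block $t_1Q$, let its $\mathcal{BC}$-block and $\mathcal{CB}$-block be $1$ and $-1$, and let its other blocks be zero. We obtain a second generator $\gamma_2$. Let $Q_2$ be the augmentation of the coefficient of $t_2^2$ in the $\mathcal{AA}$-block, where $t_2=(\gamma_2-\gamma_2^{-1})/2$.

The fixed divisor of a primitive polynomial of degree at most $\rho$ divides $\rho!$. So there is an integer $x$ with $\ord_p\mathcal{P}(x)\leq\ord_p(\rho!)$. Let $L$ be the cyclic extension of degree $p^e$ defined by $\gamma_1\mapsto\gamma$ and $\gamma_2\mapsto\gamma^x$, and put $t=\gamma-1$. The Gram matrix over $L$ has the following properties:
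\begin{itemize}
\item its $\mathcal{AA}$-block is $t^2(Q_1+xQ+x^2Q_2)$ modulo $I^3$;
\item its $\mathcal{BC}$-block is $xt\cdot1$ modulo $I^2$;
\item apart from the blocks $\mathcal{BC}$ and $\mathcal{CB}$, the rows $\mathcal{A},\mathcal{B},\mathcal{C}$ have entries in $I^2$.
\end{itemize}

Give the indices in $\mathcal{A},\mathcal{B},\mathcal{C},\mathcal{D}$ the weights $1,\frac12,\frac12,0$, respectively. The total weight is $\rho$. The $I$-adic order of each entry is at least the sum of the weights of its indices, and it is strictly larger outside the blocks $\mathcal{AA}$, $\mathcal{BC}$, $\mathcal{CB}$ and $\mathcal{DD}$. So the Pfaffian is congruent to
$$\pm\Pf((B_K)_{(r)})\,\mathcal{P}(x)\,t^\rho\pmod{I^{\rho+1}}.$$
The coefficient of $t^\rho$ has valuation less than $e$, while $t^\rho$ has order at least $p^e$ in $I^\rho/I^{\rho+1}$. By \eqref{eq:main}, we conclude that $\theta_L\not\equiv0\pmod{I^{\rho+1}}$. There are infinitely many such $L$, since $L$ is ramified at $q_1$.
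\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:II}, uniqueness]
Use the fields $L$ just constructed. If $r^-=0$, then $\mathcal{B}$ and $\mathcal{C}$ are empty, so $\beta_L=0$, and we put $j=2$. If instead $r^+-r^-\leq1$, we put $j=1$. In either case $\Pf_{h_j}(P_1\wedge\dots\wedge P_r)$, or one of its coordinates if $r$ is odd, equals $\pm\mathcal{P}(x)t^\rho$. So $\theta_L$ determines $\pm\eta_K$ modulo $p^{e-\ord_p(\rho!)}$. Let $e$ tend to infinity. The same argument determines $\eta_K$ itself when all the signs are $+$.
\end{proof}

\section{Completion of proof: varying the imaginary quadratic field}\label{sec:variation}
\subsection{Admissible primes common to many fields}
Fix a basis $P_1,\dots,P_r$ of $S(\Q)$.

\begin{lem}\label{lem:common}
For every $n$ there are primes $\ell_1,\dots,\ell_r$ with $\epsilon_{\ell_i}=1$, which are $n$-admissible for all $K\in\mathcal{K}$ with $D_K\leq n$, such that $V=(v_i(P_a))$ is invertible.
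\end{lem}
\begin{proof}
The compositum $F$ of these fields is unramified at $Np$, so it is linearly disjoint from $\Q(M)$. Choose $\sigma\in G_\Q$ acting as $\tau$ on $F$ and as $\mathrm{diag}(1,2)$ on $M$.

The $P_a$ are independent in $\HH^1(\Q,E[p])$. As in Step 3 above, they define a surjection $G_{F(M)}\to E[p]^r$. Let $g\in G_{F(M)}$. A large prime $\ell$ whose Frobenius is close to $g\sigma$ is $n$-admissible for all these fields and has $\epsilon_\ell=1$. Up to a unit independent of $a$, the value $v_\ell(P_a)\bmod p$ is the class of $P_a(g)+P_a(\sigma)$ in $E[p]/(\sigma-1)\simeq\F_p$. So each column of $V\bmod p$ can be prescribed up to a scalar.
\end{proof}

For each $K\in\mathcal{K}$ with $D_K\leq n$, complete $\ell_1,\dots,\ell_r$ to a core set and use it in \eqref{eq:eta}. By a diagonal argument, one subsequence of the integers $n$ makes $\eta_{K,n}$ converge for every $K\in\mathcal{K}$. Write $m=\ell_1\cdots\ell_r$. By \eqref{eq:independent}, neither $\phi_m$ nor $V$ depends on $K$. So in \eqref{eq:eta} only the divisor $Z_K$ varies, and we have to compare the values $\phi_m(Z_K)$.

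\subsection{Identities in the Hecke algebra}
Let $\widetilde{\mathbb{T}}$ be the full Hecke algebra of level $Nm$ over $\Z_p$, localized at the maximal ideal $\mathfrak m$ of $\phi_m$. Let $\mathbb{T}$ be its image in the endomorphisms of $\Z_p[X_m]_{\mathfrak m}$. By (H2), the conductor of $E[p]$ is $N$. So every eigenform $g$ occurring in $\mathbb{T}$ is a newform of level $Nm$, and $\mathbb{T}$ embeds in $\prod_g\overline{\Q}_p$.

Fix an isomorphism $\overline{\Q}_p\simeq\mathbb{C}$. Let $\phi_g$ be the real-valued eigenfunction on $X_m$ attached to $g$, and let $g^-$ be the minus part of the modular symbol of $g$. We regard $g^-$ as a functional on $\mathcal{H}=\HH_1(X_0(Nm),\mathrm{cusps};\Z_p)$.

Fix a non-zero $\Z$-valued minus modular symbol $f^-$ for $f$. Let $[\ell]$ be the operator on modular symbols induced by $z\mapsto\ell z$, and put
$$\psi=\prod_{\ell\mid m}(1-[\ell])f^-\bmod p^n.$$
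We have $U_\ell f^-=a_\ell f^--[\ell]f^-$ and $U_\ell[\ell]f^-=\ell f^-$. Since $a_\ell\equiv\ell+1\pmod{p^n}$, it follows that $U_\ell\psi=\psi$. So $\psi$ is a functional on $\mathcal{H}$ with the same Hecke eigenvalues as $\phi_m$.

\begin{lem}[Transfer of identities]\label{lem:transfer}
Let $j\geq1$, let $Z,Z'\in\Z_p[X_m]$, and let $Y,Y'\in\mathcal{H}$. Suppose that $\phi_g(Z)^j\,g^-(Y')=\phi_g(Z')^j\,g^-(Y)$ for every $g$ occurring in $\mathbb{T}$. Then
$$\phi_m(Z)^j\,\psi(Y')=\phi_m(Z')^j\,\psi(Y).$$
\end{lem}
\begin{proof}
The module $\Z_p[X_m]_{\mathfrak m}$ is cyclic by Theorem \ref{thm:raising}.(1). The module $\mathcal{H}^-_{\mathfrak m}$ is cyclic by \cite[Theorem 2.1]{Wil95}, since $p\nmid Nm$ and $\mathfrak m$ is not Eisenstein. Choose generators, and let $z,z',y,y'\in\widetilde{\mathbb{T}}$ be coordinates of the images of $Z,Z',Y,Y'$.

The functionals $\phi_g$ and $g^-$ do not vanish on the generators. So $z^jy'-z'^jy$ vanishes at every $g$, and hence is zero in $\mathbb{T}$. Now apply the homomorphism $\mathbb{T}\to\Z/p^n$ given by the common eigenvalues of $\phi_m$ and $\psi$.
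\end{proof}

\subsection{Proof of Theorem \ref{thm:III}.(1)}
Put $Y_K=\sum_{a\bmod D_K}\chi_K(a)\{\infty,a/D_K\}$. Let $g$ occur in $\mathbb{T}$, and let $K\in\mathcal{K}$ with $D_K\leq n$. Birch's formula and Gross's formula \cite{Gro87}, in the generality of \cite[Theorem 1.2]{CST14}, give
$$g^-(Y_K)=C_g\sqrt{D_K}\,L(g\otimes\chi_K,1),\qquad\phi_g(Z_K)^2=C_g'\,L(g,1)\sqrt{D_K}\,L(g\otimes\chi_K,1).$$
The constants $C_g$ and $C_g'$ do not depend on $K$. So Lemma \ref{lem:transfer} applies with $j=2$ to any two such fields $K$ and $K'$.

The primes of $m$ are inert in $K$, so
$$\psi(Y_K)=\prod_{\ell\mid m}(1-\chi_K(\ell))\,f^-(Y_K)=2^rf^-(Y_K).$$
We obtain
$$\phi_m(Z_K)^2f^-(Y_{K'})\equiv\phi_m(Z_{K'})^2f^-(Y_K)\pmod{p^n}.$$
Divide by $(\det V)^2$ and pass to the limit in \eqref{eq:eta}. The result is
$$f^-(Y_{K'})\,\eta_K\otimes\eta_K=f^-(Y_K)\,\eta_{K'}\otimes\eta_{K'}.$$
Finally, $f^-(Y_K)$ is a fixed non-zero multiple of $L^{\mathrm{alg}}(E^K)$, and $\eta_K\neq0$. This proves part (1) and Corollary \ref{cor:rational}.\qed

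\subsection{Proof of Theorem \ref{thm:III}.(2)}
The first assertion follows from Remark \ref{rem:plus} and the uniqueness proved in \S\ref{sec:supply}. For the second, fix $K'\in\mathcal{K}$ and write $D=D_K$ and $D'=D_{K'}$.

For an odd square-free level $N_1$ prime to $DD'$, put
$$Y_K^{N_1}=\sum_Q\omega(Q)\,C_Q\in\HH_1(X_0(N_1),\mathrm{cusps};\Z).$$
Here $Q=[a,b,c]$ runs over the $\Gamma_0(N_1)$-classes of binary quadratic forms of discriminant $DD'$ with $N_1\mid a$. The cycle $C_Q$ is the associated oriented geodesic, and $\omega$ is the genus character attached to $-D'$. The reflection $z\mapsto-\bar z$ sends $C_{[a,b,c]}$ to $C_{[-a,b,-c]}$, and $\omega([-a,b,-c])=-\omega([a,b,c])$. So $Y_K^{N_1}$ lies in the minus part.

Let $g$ be a newform of weight $2$ and level $N_1$. Its eigenspace in Kohnen's plus space of weight $3/2$ and level $4N_1$ is spanned by one form $\sum c_g(n)q^n$ with real coefficients \cite{Koh82}. By \cite[Theorem 3]{Koh85},
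\begin{equation}\label{eq:kohnen}
g^-(Y_K^{N_1})=C_g''\,c_g(D')\,c_g(D),
\end{equation}
where $C_g''\neq0$ is independent of $D$.

Now let $g$ occur in $\mathbb{T}$, and let $D,D'\leq n$. The ternary theta lift of $\phi_g$ is a possibly zero multiple of $\sum c_g(n)q^n$. Up to a constant, its $D$-th coefficient is $w_1^{-1}$ times the sum of $\phi_g$ over all Gross points of conductor $1$ for $K$; see \cite[\S12]{Gro87} and \cite{BSP90}. These points form $\Pic(\mathcal{O}_K)$-orbits which are permuted simply transitively by the group of Atkin--Lehner involutions. As in Remark \ref{rem:signs}, these involutions fix $\phi_g$. Therefore $\phi_g(Z_K)$ is $c_g(D)$ times a constant independent of $K$.

Together with \eqref{eq:kohnen}, this shows that Lemma \ref{lem:transfer} applies with $j=1$. We get
\begin{equation}\label{eq:linear}
\phi_m(Z_K)\,\psi(Y_{K'}^{Nm})=\phi_m(Z_{K'})\,\psi(Y_K^{Nm}).
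\end{equation}

It remains to compute $\psi(Y_K^{Nm})$. Let $\ell\mid m$ and $N\mid N_1\mid Nm/\ell$. Since $\ell$ is inert in both $K$ and $K'$, the discriminant $DD'$ is a non-zero square modulo $\ell$. So each form has exactly two isotropic lines modulo $\ell$, and its automorphs fix both of them. Hence the map $z\mapsto z$ sends $Y_K^{N_1\ell}$ to $2Y_K^{N_1}$.

The map $z\mapsto\ell z$ sends $C_{[a,b,c]}$ to $C_{[a/\ell,b,c\ell]}$, and this multiplies $\omega$ by $\chi_{K'}(\ell)=-1$. By the same count, it sends $Y_K^{N_1\ell}$ to $-2Y_K^{N_1}$. Using \eqref{eq:kohnen} for $f$, we find
$$\psi(Y_K^{Nm})=4^rf^-(Y_K^N)\bmod p^n,\qquad f^-(Y_K^N)=C_f\,c(D')\,c(D),$$
where $C_f\neq0$ is independent of $K$ and $n$.

Substitute this into \eqref{eq:linear}, divide by $\det V$, and pass to the limit in \eqref{eq:eta}. We obtain
$$c(D')^2\,\eta_K=c(D')\,c(D)\,\eta_{K'}.$$
Since $L(E^{K'},1)\neq0$, we have $c(D')\neq0$ by \cite[Corollary 1]{Koh85}. So $\eta_E=\eta_{K'}/c(D')$ has the required property.\qed

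\end{document}
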